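\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\Fp}{\mathbb F_p}\newcommand{\kk}{\Bbbk}
\newcommand{\CC}{\mathcal C}\newcommand{\BB}{\mathcal B}\newcommand{\ZZ}{\mathcal Z}
\newcommand{\sfs}{\mathsf s}\newcommand{\sfp}{\mathsf p}
\newcommand{\sfh}{\mathsf h}\newcommand{\sfe}{\mathsf e}
\newcommand{\hh}{\mathsf H}\newcommand{\nn}{\mathfrak n}
\newcommand{\triv}{\mathsf{triv}}\newcommand{\vt}{\vartheta}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ct}{ct}\DeclareMathOperator{\st}{st}
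\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\centerline{\Large\bf Characters of finite dimensional representations of}
\vskip 2pt
\centerline{\Large\bf rational Cherednik algebras in positive characteristic}
\vskip 4mm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The graded character of the simple module with trivial lowest weight over the rational Cherednik algebra of $S_n$ is determined in every characteristic $p>0$, for all $n$ and all parameters. The answer is a recursion along Farey fractions, whose simplest case is the formula of Berest, Etingof and Ginzburg. A conjecture of Etingof and Rains follows. For $p>n$, a family of other lowest weights is treated as well.
\end{abstract}

\section{Main results}

\subsection{Preliminaries}
Let $\kk$ be an algebraically closed field of characteristic $p>0$, let $t\in\{0,1\}$ and $c\in\kk$. The rational Cherednik algebra $\hh$ is generated by $S_n$ and two families of commuting variables $x_1,\dots,x_n$ and $y_1,\dots,y_n$, permuted by $S_n$, with
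\[
[y_i,x_j]=c\,s_{ij}\quad(i\ne j),\qquad [y_i,x_i]=t-c\sum\nolimits_{j\ne i}s_{ij}.
\]
It is graded by $\deg x_i=1$, $\deg y_i=-1$. For a simple $\kk S_n$-module $\tau$, the standard module $\kk[x]\otimes\tau$ has a unique simple graded quotient $L(\tau)$. Put $L_n=L(\triv)$. We assume $c\ne0$, since for $c=0$ the module $L_n$ is $\kk$ or $\kk[x]/(x_1^p,\dots,x_n^p)$. When $p\nmid n$, passing to the $(n-1)$-dimensional reflection representation $\mathfrak h$ divides the characters by $(1-z^p)/(1-z)$ if $t=1$, and preserves them if $t=0$, see \cite[Proposition 2.2]{BB}.

Over $\mathbb C$, for $t=1$ and $c>0$, it was proved in \cite{BEG} that the algebra attached to $\mathfrak h$ has a finite dimensional simple module only if $c=r/n$ with $(r,n)=1$. This module is $L(\triv)$, and its character is
\begin{equation}\label{beg}
\det\nolimits_{\mathfrak h}(1-z^rw)/\det\nolimits_{\mathfrak h}(1-zw).
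\end{equation}
Over $\kk$, the module $L_n$ is finite dimensional for all parameters, and \eqref{beg} usually fails. We find the formula that replaces it, with no restriction on $n,p,t,c$.

We write $\sfs_\tau,\sfp_\lambda,\sfh_\lambda,\sfe_\lambda$ for the Schur, power sum, complete and elementary symmetric functions, and use the Hall pairing $\langle\,,\rangle$ and plethystic brackets. Put $\mathsf z_\lambda=\langle\sfp_\lambda,\sfp_\lambda\rangle$ and $\lambda!=\prod\lambda_i!$. Let $\ct(\tau)$ be the sum of the contents of the boxes of $\tau$, and let $\nabla^x\sfs_\tau=z^{x\ct(\tau)}\sfs_\tau$. A graded $\hh$-module has \emph{numerator} $\sum_\tau R_\tau(z)\sfs_\tau$ if its graded Brauer character is
\[
w\longmapsto\sum\nolimits_\tau R_\tau(z)\chi_\tau(w)\big/\det\nolimits_{\mathbb C^n}(1-zw).
\]
The sign $\doteq$ means equality up to a power of the grading variable.

\subsection{The character formula}
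Attach to the parameters three numbers:
\[
\begin{array}{l|ccc}
 & N & e & \theta\\ \hline
t=1,\ c\in\{1,\dots,p-1\} & p & 1 & c/p\\
t=1,\ c\notin\Fp & p & p & 0\\
t=0 & 1 & p & 0
\end{array}
\]
A \emph{fraction of order $n$} is a number $m/j$ with $m\in\Z$, $0<j\le n$ and $e\mid j$. For $n\ge e$, let $a/b$, in lowest terms, be the largest fraction of order $n$ strictly less than $\theta$. Put
\[
r=N(b\theta-a),\qquad n=qb+n',\quad 0\le n'<b.
\]
Thus $r=bc-ap$ if $e=1$. If $e=p$, then $a=-1$, $b=p\lfloor n/p\rfloor$, $r=N$ and $q=1$. For a partition $\mu$ of $q$, define a symmetric function and an operator
\begin{equation}\label{B}
B_\mu(T)=\sum_{\lambda\vdash q}\frac{\chi_\mu(\lambda)}{\mathsf z_\lambda}\prod_i(1-T^{e\lambda_i})\,\sfp_{b\lambda_i},
\qquad
\mathbb B_\mu=\nabla^{-r/b}\circ B_\mu(z^N)\circ\nabla^{r/b}.
\end{equation}

\begin{theorem}[Character formula]\label{main}
Define $R_n=\sfs_{(n)}+O(z)$ recursively by
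\[
R_n=\prod_{i=1}^n(1-z^{Ni})\cdot\sfs_{(n)}\quad(0\le n<e),\qquad\qquad
R_n\doteq\mathbb B_{(q)}R_{n'}\quad(n\ge e).
\]

{\sf(i)} Unless $t=c=1$ and $n=p$, the module $L_n$ has numerator $R_n$.

{\sf(ii)} If $t=c=1$, then $L_p$ has the same character as for $t=1$, $c\notin\Fp$.
\end{theorem}

Suppose that $e=1$ and $b=n$. Then $R_n=(1-z^p)\sum_i(-z^r)^i\sfs_{(n-i,1^i)}$, which is \eqref{beg}. This happens whenever $c\equiv r/n$ with $r>0$, $(r,n)=1$ and $p>nr$. So the character formula of \cite{BEG} is a large $p$ limit of Theorem \ref{main}.

\begin{corollary}[Dimension formula]\label{dim}
In case {\sf(i)}, for $n\ge e$, one has
\[
\frac{\dim L_n}{n!}=\frac{\dim L_{n'}}{n'!}\cdot[u^q]\,\exp\Bigl(Ne\sum_{k\ge1}\frac{(kr)^{kb-1}}{(kb)!}\,u^k\Bigr).
\]
\end{corollary}

For example, if $t=1$ and $p/2<c\le2p/3$, then $\dim L_4=pr^2(3p+8r)$, where $r=2c-p$.

\begin{remark}
The following cases were known. For generic $c$, the case $p>n$ is in \cite{DSa}, and the case $p\mid n$, $t=1$ (for $\mathfrak h$) is in \cite{DSu}. For generic $c$ and $p\mid n-1$, the cases $t=0$ and $p=2$ are in \cite{CK}. For $c\in\Fp^\times$, the value $c=1/n$ was treated in \cite{Li}, and the group $S_3$ in \cite{Li,BB}. For $p\gg n$, a dependence on Farey intervals is expected from localization on the Hilbert scheme \cite{BFG} and from the wall-crossing picture of Bezrukavnikov and Okounkov, cf.\ \cite{Lo}. $\lozenge$
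\end{remark}

\subsection{Generic parameters}
Put $[k]_z=(1-z^k)/(1-z)$ and $[k]_z!=[1]_z\cdots[k]_z$.

\begin{corollary}[Etingof--Rains conjecture]\label{ER}
Let $n\ge p$, and let $n'$ be the remainder of $n$ modulo $p$. For $t=0$, the Hilbert series of $L_n$ is
\[
h(z)=[p]_z\,[n']_z!\,\Bigl(\binom{n-1}{n'-1}z^{n'+1}+\sum_{i=0}^{n'}\binom{n-n'-2+i}{i}z^i\Bigr).
\]
For $t=1$ and every $c\notin\Fp$, it is $[p]_z^{\,n}\,h(z^p)$.
\end{corollary}

\begin{remark}
The conjecture is recorded in \cite{CK}, where $\mathfrak h$ is used, so that the exponent $n$ becomes $n-1$. The factor $[p]_{z^p}!$ printed there for $t=1$ should be $[p]_{z^p}$, as the sentence following that formula indicates. For $p\mid n$ we get the Hilbert series predicted in \cite[\S5]{Li}. $\lozenge$
\end{remark}

\subsection{Other lowest weights}
Let $p>n$ and $e=1$. Iterating $n\mapsto n'$ gives an expansion $n=q_1b_1+\dots+q_kb_k$. Each step has its own operators \eqref{B}.

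\begin{theorem}\label{other}
For any partitions $\mu^i\vdash q_i$, the module $L(b_1\mu^1+\dots+b_k\mu^k)$ has numerator $\doteq\mathbb B_{\mu^1}\cdots\mathbb B_{\mu^k}(1)$.
\end{theorem}

For $0<c<p/n$ this covers all lowest weights. In general it does not, and we do not determine the remaining characters.

\begin{remark}
Formula \eqref{B} is a modular analogue of the expression $\sfs_\mu[\sfp_b]\,\sfs_\nu$ for minimally supported modules over $\mathbb C$, see \cite[Theorem 1.4]{EGL} and \cite{SV,Wi}. Those results, and the Morita equivalences of \cite{BC}, guided our construction, but they are not used in the proofs. $\lozenge$
\end{remark}

\subsection{Structure of the paper}
In \S2 we enlarge the set of Dunkl--Opdam weights of $\hh$ to a category of chambers. This is a version of the categories introduced by Webster \cite{We1,We2}, and it allows us to move $\theta$ next to $a/b$. In \S3 we prove a trace formula that recovers a character from weight multiplicities. In \S4 we construct simple modules for $n$ points from simple modules for $n'$ points, using wheel conditions like those of \cite{FJMM}. The results above are deduced in \S5.

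\section{The category of chambers}

\subsection{Chambers}
Let $\eps$ be a positive infinitesimal, $\Gamma$ the ring of bounded elements of the ordered field $\R(\eps)$, and $\st:\Gamma\to\R$ the standard part. Put $C=(\Z/e)\times\Gamma$ and identify $\Gamma$ with $\{0\}\times\Gamma$. A \emph{component} of $C^n$ is obtained by fixing the $\Z/e$-coordinates. Let $|\eta|$ be the sum of the $\Gamma$-coordinates of $\eta\in C^n$. The group $W=\Z^n\rtimes S_n$ acts on $C^n$, and we define $|w|$ by $|w\eta|=|\eta|+|w|$.

Choose $\theta'\in\Gamma$ and put $\vt=(1,\theta')\in C$. For $m\in\Z$ and $i\ne j$, consider the functions
\[
\text{\emph{walls}:}\quad \eta_i-m,\quad \eta_i-\eta_j-\vt-m;\qquad\qquad\text{\emph{roots}:}\quad\eta_i-\eta_j-m.
\]
Each is regarded as defined only on those components where it takes values in $\Gamma$. A point is \emph{generic} if no wall or root vanishes at it. A \emph{chamber} is a nonempty subset of a component given by prescribing a strict sign for every wall. We identify chambers with the same signs for different $\theta'$.

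\begin{lemma}\label{farey}
A chamber for $\theta'$ is a chamber for $\theta''$, provided that no fraction of order $n$ lies between $\theta'$ (excluded) and $\theta''$ (included).
\end{lemma}

\begin{proof}
Put $\eta_0=0$. The signs amount to finitely many inequalities $\eta_i-\eta_j<m+k\theta'$ on the $\Gamma$-coordinates. Here $k=0$ if $ij=0$, and $k=\pm1$ otherwise. Moreover, $k$ is congruent to the difference of the $\Z/e$-coordinates. Such a system is solvable if and only if the right sides have positive sum along every simple cycle. Each of these sums is $m+j\theta'$ with $|j|\le n$ and $e\mid j$.
\end{proof}

The objects of our category $\CC_n$ are the chambers for $\theta'=\theta-\eps$. By the lemma, they are the chambers for any $\theta'\in(a/b,\theta)$, or for any $\theta'$ at all if $n<e$. They include the chambers for $\theta'=\theta$. We denote an object by any of its points.

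\subsection{Morphisms}
Let $S=\Z[\hbar,\kappa,v_1,\dots,v_n]$. The substitution $(\eta_i,\vt,1)\mapsto(v_i,\kappa,\hbar)$ turns a wall or root $\omega$ into a linear form $\hat\omega\in S$. Let $W$ act on $S$ so that $\omega\mapsto\hat\omega$ is equivariant. For $\eta,\eta'$ in one component, and a root $\alpha$ with reflection $s_\alpha$, put
\[
\varphi(\eta,\eta')=\prod_{\text{walls }\omega:\ \omega(\eta)>0>\omega(\eta')}\hat\omega,\qquad\qquad\partial_\alpha=\hat\alpha^{-1}(1-s_\alpha).
\]
Following the residue construction of \cite{GKV}, let $\Hom(\eta,\eta')$ consist of the finite sums $\sum f_ww\in\Frac(S)\rtimes W$, over $w$ with $w\eta$ in the component of $\eta'$, such that:
\begin{itemize}
\item[(a)] the denominator of $f_w$ is a product of pairwise non-proportional root forms, and $f_w+f_{s_\alpha w}$ has no pole along $\hat\alpha$, for any root $\alpha$;
\item[(b)] the numerator of $f_w$ is divisible by $\varphi(w\eta,\eta')$.
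\end{itemize}
Condition (a) says that for each $\alpha$ the sum is a combination of the elements $w$ and $\partial_\alpha w$ with coefficients having poles only along other roots. This is preserved by products. So is (b), because $\varphi(\eta,\eta'')$ divides $\varphi(\eta,\eta')\varphi(\eta',\eta'')$. Thus $\CC_n$ is a category. We grade it by $\deg(f_ww)=-|w|$.

Call a path between generic points \emph{minimal} if it crosses each wall and each root at most once, and crosses roots only at points where nothing else vanishes. Attach to it the product of the following \emph{elementary} morphisms: the factor $\varphi$ for each crossing of walls, and $\partial_\alpha$ whenever a root $\alpha$ passes from positive to negative. For generic $\eta,\eta'$, let $r_w$ be $w$ followed by the morphism of some minimal path from $w\eta$ to $\eta'$.

\begin{proposition}\label{basis}
For any choice of the paths, the $r_w$ form a basis of the left $S$-module $\Hom(\eta,\eta')$.
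\end{proposition}

\begin{proof}
Let $\ell(w)$ be the number of roots that are positive at $w\eta$ and negative at $\eta'$, and let $D_w$ be the product of their forms. Expanding the divided differences gives
\[
r_w=\varphi(w\eta,\eta')D_w^{-1}\,w+(\text{terms with smaller }\ell).
\]
Hence the $r_w$ are independent. Let $f$ be a morphism, and take $w$ in its support with $\ell(w)$ maximal. If $\alpha$ does not separate $w\eta$ from $\eta'$, then $\ell(s_\alpha w)>\ell(w)$, so $f_{s_\alpha w}=0$. The same vanishing holds if $\alpha$ is not defined at $\eta'$. By (a), $f_w$ has no pole along such $\hat\alpha$. So $f_w\in S\,\varphi(w\eta,\eta')D_w^{-1}$. Subtract a multiple of $r_w$ and continue.
\end{proof}

The leading coefficients of the $r_w$ stay nonzero under any specialization of $\hbar,\kappa$, over $\Z$ or over $\kk$. So the specialized morphism spaces still embed in the corresponding smash products with $W$.

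\subsection{Modules}
Specialize $\hbar=\kappa=0$ and tensor with $\kk$. A \emph{module} over $\CC_n$, or over a full subcategory, is a graded linear functor $\eta\mapsto M_\eta=\bigoplus_dM_{\eta,d}$ to finite dimensional $\kk$-spaces, on which the $v_i$ are nilpotent. The restriction of a simple module to a full subcategory is simple or zero. Conversely, we have:

\begin{lemma}\label{ext}
A simple module $U$ over a full subcategory $\mathcal D$ extends to a simple $\CC_n$-module $M$. A morphism $f$ acts on $M$ by zero if all composites $g'fg$ that lie in $\mathcal D$ act on $U$ by zero.
\end{lemma}

\begin{proof}
Take the quotient of the induced functor by its largest subfunctor vanishing on $\mathcal D$. Only the finiteness conditions need proof. Symmetric polynomials in $v$ are central. Those without constant term kill $U$, hence $M$, so the $v_i$ are nilpotent.

For finite dimensionality it suffices to show that $\Hom(\eta_0,\eta)$ is finitely generated over $\End(\eta_0)$. Suppose that the set formed by $0$ and the coordinates of $w\eta_0-\eta$ has a gap longer than $1$. Shift all coordinates beyond this gap by $1$ towards $0$, obtaining a point $w'\eta_0$. The value of any wall or root at $w'\eta_0$ lies between its values at $w\eta_0$ and $\eta$. Hence we may choose $r_w\in r_{w'}\End(\eta_0)$. Only finitely many $w$ have no such gap.
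\end{proof}

Put $F_M(\eta)=\sum_d\dim M_{\eta,d}\,T^d$. Then $F_M(w\eta)=T^{-|w|}F_M(\eta)$.

A \emph{Serre triple} consists of chambers $\eta_{++},\eta_{+-},\eta_{--}$ that differ only in the signs of two walls $\omega,\omega'$, as indicated. We require that $\alpha=\omega-\omega'$ be a root, and that $s_\alpha$ exchange $\omega,\omega'$ and preserve $\eta_{++}$ and $\eta_{--}$. The next lemma is the categorical Serre relation of \cite{KL}.

\begin{lemma}\label{serre}
For a Serre triple, $2F_M(\eta_{+-})=F_M(\eta_{++})+F_M(\eta_{--})$.
\end{lemma}

\begin{proof}
Put $\partial=\partial_\alpha$. We have $\partial^2=0$ and $\partial\hat\omega-\hat\omega'\partial=1$. So the image of $\partial$ equals its kernel on $M_{++}$ and on $M_{--}$. Also, $m\mapsto(\partial\hat\omega m,\partial m)$ is an isomorphism $M_{+-}\to\partial M_{--}\oplus\partial M_{++}$, with inverse $(m_1,m_2)\mapsto m_1-\hat\omega'm_2$.
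\end{proof}

\subsection{Passage to the Cherednik algebra}
The Dunkl--Opdam elements $u_i=x_iy_i-c\sum_{j<i}s_{ij}$ commute. Together with $S_n$ they satisfy the relations of the degenerate affine Hecke algebra. Let $\gamma\in S_n$ be the cycle $i\mapsto i+1$. Let $W$ act on $\kk(u)$ with translations scaled by $t$. Denote by $\sigma_i\in W$ the simple transpositions, and put $\pi(m_1,\dots,m_n)=(m_n+1,m_1,\dots,m_{n-1})$. Cherednik's difference-reflection representation gives a homomorphism $\hh\to\kk(u)\rtimes W$ that fixes the $u_i$, with
\begin{equation}\label{diff}
s_{i,i+1}\mapsto\sigma_i+\frac{c}{u_i-u_{i+1}}(1-\sigma_i),\qquad x_1\gamma\mapsto\pi,\qquad\gamma^{-1}y_1\mapsto\pi^{-1}u_1.
\end{equation}
See \cite{Su} and \cite[\S2]{We1}. The identities involved have coefficients in $\Z[t,c]$, so they hold over $\kk$.

Take $\theta'=\theta$ and $\Lambda=(\Z/e)\times\frac1N\Z\subset C$. Define $\Lambda\to\kk$, $\zeta\mapsto\bar\zeta$, by $(j,m/N)\mapsto jc+mt$, omitting $jc$ if $e=1$. This homomorphism has kernel $\Z$ and sends $\vt$ to $c$. For $\zeta\in\Lambda^n$ put $\eta(\zeta)_i=\zeta_i+\frac{i}{N(n+1)}$. Given a $\CC_n$-module $M$, set
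\[
M^\hh=\bigoplus\nolimits_{\zeta\in\Lambda^n/\Z^n}M_{\eta(\zeta)},\qquad\deg M_{\eta(\zeta),d}=N(d+|\zeta|),
\]
where different representatives $\zeta$ are identified by translations.

\begin{proposition}\label{transfer}
The space $M^\hh$ is a graded $\hh$-module, and $u_i$ acts on $M_{\eta(\zeta)}$ by $\bar\zeta_i+v_i$. If $M$ is simple, then $M^\hh$ is simple or zero.
\end{proposition}

\begin{proof}
Consider the hyperplanes on which a $\Gamma$-coordinate, or a difference of two, lies in $\frac1N\Z$. They include all walls and roots. They cut $C^n$ into simplices, each containing one permuted point $\eta(\zeta)$. The $n+1$ neighbours of $\eta(\zeta)$ are permutations of $\eta(\sigma_i\zeta)$ and $\eta(\pi^{\pm1}\zeta)$, where $\pi$ acts with step $1/N$. Substitute $u=\bar\zeta+v$ in \eqref{diff}, and read $\sigma_i,\pi^{\pm1}$ as these permutations. The resulting elements of $\kk(v)\rtimes W$ satisfy the relations of $\hh$.

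We compare them with the elementary morphisms between neighbours. A \emph{unit} is a rational function invertible at $v=0$.
\begin{itemize}
\item Under $\pi$ no wall passes from positive to negative. Under $\pi^{-1}$ one does exactly when $\bar\zeta_1=0$. In that case $u_1$ is its form, and otherwise $u_1$ is a unit.
\item If $\bar\zeta_i\ne\bar\zeta_{i+1}$, the diagonal term of $s_{i,i+1}$ is regular at $v=0$. The other term is a unit times $(u_i-u_{i+1}-c)\sigma_i$. The factor in parentheses is a unit unless a wall passes from positive to negative, and then it is the form of that wall.
\item If $\bar\zeta_i=\bar\zeta_{i+1}$, a root $\alpha$ is crossed, and $s_{i,i+1}-1=\pm(c-v_i+v_{i+1})\partial_\alpha$ is a unit times $\partial_\alpha$.
\end{itemize}
So $\hh$ acts on $M^\hh$. Polynomials in $u$ give the projections to the summands, and all units. Hence the image of $\hh$ contains all elementary morphisms between neighbours. By Proposition \ref{basis} it contains all morphisms between the objects $\eta(\zeta)$, which proves the last claim.
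\end{proof}

\section{Results on characters}

\subsection{Segments}
Call a function $F$ on chambers, with values in $\Z((T))$, \emph{admissible} if $F(w\eta)=T^{-|w|}F(\eta)$ and $F$ satisfies the relation of Lemma \ref{serre}. Take $\theta'\notin\Q$.

Consider words containing $n$ letters $[y]$, $y\in C$, and one letter $*$. Replace each $[y]$ by the coordinate $y+k\delta$, where $k\in\Z$ is its position relative to $*$ and $\delta>0$ in $\Gamma$ is sufficiently small. This gives a chamber. So $F$ becomes a linear functional on words, and it respects the following relations:
\begin{itemize}
\item $[y+1]=T^{-1}[y]$;
\item $[y]$ commutes with $[y']$ unless $y-y'\in\pm\vt+\Z$, and with $*$ unless $y\in\Z$;
\item $(\operatorname{ad}[y])^2[y\pm\vt]=0$ and $(\operatorname{ad}[0])^2(*)=0$.
\end{itemize}
We work modulo these relations, with rational coefficients. Define a \emph{segment} $E(y,m)$ to be the iterated commutator of $[y],[y-\vt],\dots,[y-(m-1)\vt]$, in this order. By Serre's theorem, segments multiply like root vectors of $\mathfrak{sl}_\infty$:
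\[
[E(y,m),E(y-m\vt,m')]=E(y,m+m'),
\]
and two segments commute if they cannot be joined end to end modulo $\Z$.

The relations involving $*$ are the defining relations of the basic representation of $\mathfrak{sl}_\infty$, that is, of the Fock space. Thus we get elements $|\tau\rangle$ indexed by partitions, with $|\varnothing\rangle=*$, such that
\begin{equation}\label{hook}
\bigl[\,|\tau\rangle,E(-j\vt,m)\bigr]=(-1)^{\text{rows}-1}\,|\tau+\text{the rim hook with contents }j,\dots,j+m-1\rangle.
\end{equation}
The right side is zero if there is no such hook.

Let $u$ be a word containing $*$. As a function of $y$, the value $F(uE(y,m))$ is piecewise constant and continuous from the right. Its limit from the left is $F(E(y,m)u)$. Hence
\begin{equation}\label{jump}
F(uE(y_1,m))-F(uE(y_0,m))=\sum_{y_0<y\le y_1}F\bigl([u,E(y,m)]\bigr).
\end{equation}

\subsection{Standard functions}
For $\tau\vdash n$, index the coordinates by the boxes of $\tau$. Let $C_\tau$ be the cone on which the elements $\eta_\square+\ct(\square)\vt$ lie in $\Gamma$, are positive, and increase along rows and columns. (Similar tableaux appear in \cite{Ga}.) Its defining inequalities are given by walls. Put
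\[
V_\tau(\eta)=\sum_{w:\ w\eta\in C_\tau}T^{|w|}.
\]
As a function on chambers, $V_\tau$ does not depend on $\theta'$.

\begin{proposition}\label{expand}
{\sf(i)} An admissible function has a unique expansion $F=\sum_\tau m_\tau(T)V_\tau$, and $m_\tau=F(|\tau\rangle)$.

{\sf(ii)} If $F=F_M$, then $M^\hh$ has numerator $\nabla^{-N\theta}\mathbf m(z^N)$, where $\mathbf m=\sum m_\tau\sfs_\tau$.
\end{proposition}

\begin{proof}
First we check that $V_\tau$ is admissible. Given a Serre triple and $w\in W$, take the mixed second difference of the indicator of $w^{-1}C_\tau$ in the signs of $\omega,\omega'$. It vanishes unless both walls occur among the defining inequalities. In that case the two coordinates exchanged by $s_\alpha$ are the boxes of equal content in a $2\times2$ square of $\tau$, and $\omega,\omega'$ link them to a third box of that square. The fourth box imposes opposite signs on two further walls exchanged by $s_\alpha$. This is impossible in a Serre triple, so the indicator is zero on all four chambers.

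Next we show $V_\tau(|\sigma\rangle)=\delta_{\sigma\tau}$. The letters of $|\sigma\rangle$ are the coordinates of the apex $o_\sigma$ of $C_\sigma$. Fix $w$, and consider the inequalities of $C_\tau$ that are equalities at $wo_\sigma$. If they do not connect all letters to $*$, the contribution of $w$ is a shuffle product of two functionals, and so vanishes on iterated commutators. Otherwise $wo_\sigma=o_\tau$. Since $\theta'\notin\Q$, this forces $\sigma=\tau$ and $w\in S_n$. These $w$ together give the value $1$ on words in which $*$ is followed by the content sequence of a standard tableau of $\tau$, and $0$ on other words. Write $|\tau\rangle$ as a commutator along a standard tableau. Exactly one of its words begins with $*$, and the claim follows.

Now $G=F-\sum F(|\tau\rangle)V_\tau$ kills all $|\tau\rangle$. We show by induction on $l$ that it kills all products $|\tau\rangle E(y_1,m_1)\cdots E(y_l,m_l)$. By \eqref{jump} and induction, the value does not change when $y_l$ moves. But it is multiplied by $T^{-m_l}$ when $y_l$ increases by $1$. So it is zero. Taking $\tau=\varnothing$ and all $m_i=1$ gives $G=0$. This proves (i).

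For (ii), let $S^\tau$ be the Specht module. By \cite[Theorem 5.1]{Gr}, the joint eigenvalues of the $u_i$ on the degree $d$ part of $\kk[x]\otimes S^\tau$, with multiplicity, are the vectors $(t\mu_i-c\ct(\square_i))_i$. Here $\mu\in\Z_{\ge0}^n$ has sum $d$, and $(\square_i)$ is any numbering of the boxes for which $\mu_i+\frac i{n+1}$ increases along rows and columns. (This is a statement about characteristic polynomials over $\Z[t,c]$, so it specializes to $\kk$.) These pairs are exactly the terms of the sums $V_\tau(\eta(\zeta))$, and $N(|w|+|\zeta|)=d-N\theta\ct(\tau)$.

So $M^\hh$ and the proposed combination of standard modules have the same weights in every degree. Weights determine the class of a module over the degenerate affine Hecke algebra \cite[Theorem 5.3.1]{Kl}, and hence its Brauer character.
\end{proof}

\subsection{The trace formula}\label{trace}
From now on $n\ge e$ and $\theta'=a/b+\eps$, unless stated otherwise. This subsection applies to admissible functions of any number of points up to $n$.

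Put $\vt_0=(1,a/b)$. It has order $b$ modulo $\Z$, and $\Z\vt_0+\Z$ meets $\R$ in $\frac eb\Z$. Any $y\in C$ can be written as $x-j\vt$ with $x\in\Gamma$, $j\in\Z$. We call $\st(x)\in\R/\frac eb\Z$ the \emph{class} of $y$. Letters of different classes commute, and $*$ commutes with letters of nonzero class. Adjoin $T^{1/b}$ and put
\[
E_{j,m}(x)=T^{-\frac ab(j+(j+1)+\dots+(j+m-1))}\,E(x-j\vt,m).
\]
Choose $j_0$ with $j_0\vt_0\in\frac eb+\Z$. Then
\begin{equation}\label{period}
E_{j+b,m}(x)=E_{j,m}(x-b\eps),\qquad E_{j+j_0,m}(x+\tfrac eb)=T^{-me/b}E_{j,m}(x-j_0\eps).
\end{equation}

Let $\nn$ be the Lie algebra with basis $E_{j,m}$, where $j\in\Z/b$ and $m\ge1$, and bracket
\[
[E_{j,m},E_{j',m'}]=\delta_{j+m,j'}E_{j,m+m'}-\delta_{j'+m',j}E_{j',m+m'}.
\]
It is the algebra of $b$-periodic strictly upper triangular band matrices. The elements $P_m=\sum_jE_{j,m}$ are the powers of the shift matrix. They commute, and the $P_{kb}$ are central. For $b\ge2$, the $E_{j,1}$ generate the positive part $\nn'$ of $\widehat{\mathfrak{sl}}_b$. For $b=1$ put $\nn'=0$. In both cases $\nn'$ is a complement to the span of the $P_{kb}$, and it contains $P_m$ for $b\nmid m$. Write $P_\rho=\prod P_{\rho_i}$.

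For $X_i\in\nn$ and $0<\st x_1<\dots<\st x_l<e/b$, put
\[
\Psi_F(\sfs_\tau;X_1\cdots X_l)=T^{-\frac ab\ct(\tau)}F\bigl(|\tau\rangle X_1(x_1)\cdots X_l(x_l)\bigr),\qquad\Psi_F(u)=\Psi_F(1;u).
\]
By \eqref{jump} and \eqref{period}, this depends neither on the $x_i$ nor on the representatives $j$. When $x_i$ moves past $x_{i+1}$, the jumps in \eqref{jump} add up to the bracket in $\nn$. So $\Psi_F(g;u)$ is defined for all symmetric functions $g$ and all $u\in U(\nn)$.

\begin{proposition}[Trace formula]\label{tr}
Put $\widetilde{\mathbf m}=\sum_\tau T^{-\frac ab\ct(\tau)}m_\tau\sfs_\tau$. Then
\[
\langle\widetilde{\mathbf m},\sfp_\rho\rangle=\prod\nolimits_i(1-T^{e\rho_i/b})\cdot\Psi_F(P_\rho).
\]
\end{proposition}

\begin{proof}
Let $u$ be a product of elements $P_k$. Move $P_m(x)$ from a small negative real $x$ to a small positive one. By \eqref{period}, the initial value is $T^{me/b}\Psi_F(g;uP_m)$. The final value is $\Psi_F(g;P_mu)$. By \eqref{jump}, \eqref{hook} and the Murnaghan--Nakayama rule, the difference is $\Psi_F(\sfp_mg;u)$. So
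\[
\Psi_F(\sfp_mg;u)=(1-T^{me/b})\,\Psi_F(g;P_mu).
\]
Iterate, and use $\Psi_F(g;1)=\langle\widetilde{\mathbf m},g\rangle$.
\end{proof}

\section{Wheels and the construction of simple modules}

\subsection{The wheel representation}
Specialize $\hbar=bh$ and $\kappa=ah$, where $h$ is a variable. For $\xi\in\R^q$ and $\eta'\in((\Z/e)\times\R)^{n'}$, let $[\xi,\eta']\in C^n$ have the coordinates
\[
\xi_l-j\vt_0\qquad(1\le l\le q,\ 0\le j<b),
\]
followed by those of $\eta'$. Call this point \emph{separated} if the $q+n'$ classes of the $\xi_l$ and $\eta'_i$ are distinct and nonzero. Similarly, let $Z_0$ be the affine subspace of $v$-space over $\Q(h)$ with coordinates $\hat\xi_l-j\kappa$, followed by $v'_1,\dots,v'_{n'}$. Here $\hat\xi$ and $v'$ are free parameters.

Since $(a,b)=1$, no root form vanishes on $Z_0$. For $b\ge2$, the walls whose forms vanish on $Z_0$ are those linking the cyclically consecutive points $j,j+1\in\Z/b$ with the same $l$. For each $l$ these $b$ walls add up to $-b\eps$.

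A \emph{wheel} in $\eta$ is a set of $b$ coordinates on which some $W$-translate of these $b$ walls is defined and negative. The values of the walls are then infinitesimal, so \emph{all points of a wheel have the same class}. For $b=1$, every coordinate is a wheel and $Z_0$ is the whole space.

Let $\ZZ_\eta$ be the set of $W$-translates $Z$ of $Z_0$ such that all walls whose forms vanish on $Z$ are defined and negative at $\eta$. Its elements correspond to the choices of $q$ disjoint wheels in $\eta$. Let $\mathcal V_\eta$ be the direct sum of the function fields of all $Z\in\ZZ_\eta$. A morphism $f:\eta\to\eta_1$ acts by
\[
(fg)_Z=\sum\nolimits_wf_w|_Z\cdot w(g_{w^{-1}Z}),\qquad Z\in\ZZ_{\eta_1}.
\]
If $w^{-1}Z\notin\ZZ_\eta$, then a wall whose form vanishes on $Z$ is positive at $w\eta$ and negative at $\eta_1$. So $f_w|_Z=0$ by condition (b). Hence the formula makes sense and respects composition.

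For a separated point, $\ZZ_\eta=\{Z_0\}$. So morphisms between separated points act through the smash product of the function field of $Z_0$ with the group
\[
W'=\bigl((\tfrac eb\Z)^q\rtimes S_q\bigr)\times(\Z^{n'}\rtimes S_{n'})\subset W.
\]
This group consists of the elements that preserve the set of all points $[\xi,\eta']$. The translation of $\xi_l$ by $e/b$ has $|w|=e$, and it shifts $\hat\xi_l$ by $eh$.

\subsection{Separated objects}
Let $\BB$ be the following category. Its objects are the $\xi\in\R^q$ with no coordinate in $\frac eb\Z$. Its morphisms are the sums $\sum f_ww$ with $w\in(\frac eb\Z)^q\rtimes S_q$ and polynomial coefficients $f_w\in\Z[h,\hat\xi]$, subject to condition (b) for the walls $\xi_l-me/b$, whose forms are $\hat\xi_l-meh$.

All objects of $\BB$ are isomorphic. For $\xi\in(0,e/b)^q$, after setting $h=0$ and tensoring with $\kk$, we get
\begin{equation}\label{endB}
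\End_\BB(\xi)=\kk[X_1,Y_1,\dots,X_q,Y_q]\rtimes S_q,\qquad X_lY_l=\hat\xi_l,\quad\deg X_l=-\deg Y_l=e.
\end{equation}

Since $n'<b$, the number $a/b$ is not a fraction of order $n'$. By Lemma \ref{farey}, every object of $\CC_{n'}$ contains a real point $\eta'$.

\begin{proposition}\label{corner}
The action on $\mathcal V$ defines a functor $[\xi,\eta']\mapsto(\xi,\eta')$ from the full subcategory of separated points to $\BB\otimes_{\Z[h]}\CC_{n'}$. It is surjective on morphisms.
\end{proposition}

\begin{proof}
Let $\eta,\eta_1$ be separated. We compute the action of $r_w$, taking a path close to the straight segment from $w\eta$ to $\eta_1$.

Suppose that $r_w$ acts nontrivially. The path can be taken through a general real point of the segment, so this point contains $q$ disjoint wheels. Inside each wheel the differences of coordinates lie in the discrete group $\Z\vt_0+\Z$. As the point is general, they are constant along the segment. So these are wheels at both ends, and $w\in W'$.

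Let $w\in W'$. Then the segment consists of points $[\xi,\eta']$. After a small change of the endpoints, classes meet each other, or the class $0$, one pair at a time. This factors $r_w$ into $w$ and morphisms between separated points, of three kinds.

1. \emph{A class passes $0$, or two classes of $\eta'$ meet.} At most one wall or root is crossed. (In the second case $b\ge3$, so $\vt_0\not\equiv-\vt_0$.) We get the corresponding elementary morphism of $\BB$ or $\CC_{n'}$.

2. \emph{A wheel meets a point of $\eta'$.} One root $\alpha$ passes from positive to negative. Two walls are crossed, namely those with the two neighbouring points of the wheel. Their forms restrict on $Z_0$ to $\hat\alpha$ and $-\hat\alpha$, and only the first wall passes from positive to negative. So the coefficient of $1\in W$ restricts to $1$. The term with $s_\alpha$ does not contribute, since $s_\alpha Z_0\ne Z_0$. The morphism acts as $1$.

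3. \emph{Two wheels meet.} Then $b$ roots, with commuting reflections, and $b$ walls pass from positive to negative. All their forms have the same restriction $\hat\alpha$ to $Z_0$. So the coefficient of $1$ is again $1$. The only other product of these reflections that preserves $Z_0$ is the full product $\sigma\in W'$, which exchanges the two wheels. Its coefficient is a ratio of $b$ wall forms to $b$ root forms. Each of the former restricts to $0$ or $\pm\hat\alpha$, and each of the latter to $\pm\hat\alpha$. So the morphism acts as $1+k\sigma$ with $k\in\{0,\pm1\}$.

All these operators are morphisms of $\BB\otimes\CC_{n'}$. By Proposition \ref{basis}, we obtain the functor.

In case 3, the element $\sigma$ is itself a morphism between the two chambers, so the operator $1$ lies in the image. Thus the image contains the polynomials, the group $W'$, the operator $1$ across events 2 and 3, and the elementary morphisms of both factors. These generate $\BB\otimes\CC_{n'}$.
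\end{proof}

\subsection{The modules}
Assume $q<p$. Let $\mu\vdash q$, and let $M'$ be a simple $\CC_{n'}$-module. Make $S^\mu$ a module over \eqref{endB}, placed in degree $0$, with $X_l=Y_l=0$. By Proposition \ref{corner}, $S^\mu\otimes M'$ is a simple module over the category of separated points. Let $M=M(\mu,M')$ be its simple extension from Lemma \ref{ext}. By that lemma, \emph{every relation between morphisms over $\Z[h]$ that holds on $\mathcal V$ holds on $M$}.

Call $[\xi,\eta']$ a \emph{block point of type $\lambda\vdash q$} if $\xi\in(0,e/b)^q$ has groups of equal coordinates of sizes $\lambda_i$, and the classes are otherwise distinct and nonzero.

\begin{proposition}\label{block}
{\sf(i)} If $\eta$ does not contain $q$ disjoint wheels, then $M_\eta=0$.

{\sf(ii)} At a block point $\eta=[\xi,\eta']$ of type $\lambda$, one has $F_M(\eta)=(\lambda!)^b\,\langle\sfs_\mu,\sfh_\lambda\rangle\,F_{M'}(\eta')$.
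\end{proposition}

\begin{proof}
In case (i), $\mathcal V_\eta=0$, so the identity of $\eta$ acts on $M$ by zero.

For (ii), let $G=(S_\lambda)^b$ permute the equal coordinates of $\eta$. It acts transitively on $\ZZ_\eta$, and the stabilizer of $Z_0$ is the diagonal $S_\lambda$. Perturb $\xi$ to get a separated point $\eta^+$. Let $\Delta$ be the product of the forms of those roots of $G$ that are positive at $\eta^+$. Let $\partial=\sum_{g\in G}g\circ\Delta^{-1}$ be the longest divided difference. The nil-Hecke algebra of $G$ acts on $M_\eta$. It is a matrix algebra of size $|G|$ over its centre, and $\partial$ has the same image as a rank one idempotent. So $\dim M_\eta=|G|\dim\partial M_\eta$ in each degree.

Every wall that changes sign between $\eta$ and $\eta^+$ equals $-\eps$ at $\eta$. So we have morphisms $i=1:\eta\to\eta^+$ and $j=\varphi(\eta^+,\eta):\eta^+\to\eta$. Both $j$ and $\Delta$ restrict on $Z_0$ to the $b$-th power of the product of the Vandermonde determinants of the groups of $\hat\xi_l$. Therefore, on $\mathcal V$,
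\[
i\,\partial j=\sum\nolimits_{\sigma\in S_\lambda}\sigma,\qquad\qquad\partial j\,i\,\partial=\lambda!\,\partial.
\]
These relations hold on $M$, and $\lambda!\ne0$ in $\kk$. So $i$ maps $\partial M_\eta$ isomorphically onto $(S^\mu)^{S_\lambda}\otimes M'_{\eta'}$. Finally, $\dim(S^\mu)^{S_\lambda}=\langle\sfs_\mu,\sfh_\lambda\rangle$ since $q<p$.
\end{proof}

\section{Proofs of the main results}

\subsection{Functions supported on wheels}
Fix an open real interval $J\subset(0,e/b)$. Consider unordered configurations of $kb$ points $x-j\vt$ modulo $\Z$, with $\st x\in J$. Let $\mathcal A_k$ be the space of $\Q((T^{1/b}))$-valued functions of such configurations that are constant between walls, satisfy the Serre relations, and vanish unless the points split into $k$ wheels. Formula \eqref{jump} holds for $f\in\mathcal A_k$, with no letter $*$ and no powers of $T$. So $f$ defines a functional $\Psi_f$ on $U(\nn)$, as in \S\ref{trace}.

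\begin{lemma}\label{local}
Let $g$ be a symmetric function of degree $q$. Suppose that $f\in\mathcal A_q$ takes the value $(\lambda!)^b\langle g,\sfh_\lambda\rangle$ at block points of type $\lambda$, for all $\lambda\vdash q$. Then $\Psi_f(P_{b\lambda})=b^{\ell(\lambda)}\langle g,\sfp_\lambda\rangle$ for all $\lambda\vdash q$.
\end{lemma}

\begin{proof}
\emph{Step 1: $\dim\mathcal A_q$ is at most the number of partitions of $q$.} Suppose that $\Psi_f(P_{b\lambda})=0$ for all $\lambda\vdash q$. The algebra $U(\nn)$ is spanned by the products $P_{b\lambda}u$, where $u$ is a word in the generators of $\nn'$. If $u$ is nonempty, then $b\ge2$ and some point is alone in its class, so the value is zero. Thus $\Psi_f=0$.

Now induct on the number of segments in a product. By \eqref{jump}, the value of $f$ on the product does not depend on the positions of the segments. So it equals a value of $\Psi_f$, and it vanishes. Hence $f=0$.

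\emph{Step 2: construction of functions.} Let $\iota_k$ be the indicator of the chambers that contain $k$ wheels of distinct classes. In such a chamber, take two points with the same $j$ modulo $b$. If $b\ge2$, they are told apart by their walls with at least two other points. If $b=1$, a wall between them is positive. So the chamber belongs to no Serre triple, and $\iota_k\in\mathcal A_k$.

The product $(ff')(\eta)=\sum_If(\eta_I)f'(\eta_{I^c})$, summed over subsets of the points, is dual to the coproduct in which letters are primitive. It therefore preserves the Serre relations. Let $g\mapsto f_g$ be the ring homomorphism with $\sfe_k\mapsto\iota_k$.

Evaluate $\iota_{k_1}\iota_{k_2}\cdots$ at a block point of type $\lambda$. Each factor takes from each group either nothing or one wheel. The number of such distributions is $(\lambda!)^b$ times the number of $0$--$1$ matrices with row sums $k_i$ and column sums $\lambda_i$. Hence $f_g$ has the block values $(\lambda!)^b\langle g,\sfh_\lambda\rangle$. By Step 1, the map $g\mapsto f_g$ is an isomorphism onto $\mathcal A_q$, and the function in the lemma is $f_g$.

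\emph{Step 3: values on segments.} Number the letters of $E_{j,kb}$ from $1$ to $kb$. The commutator is a signed sum over all choices of order for the consecutive pairs $i,i+1$, with a sign for each descent. If $i'\equiv i+1$ modulo $b$, the infinitesimal wall $\eta_i-\eta_{i'}-\vt-m$ has the value $(i'-i-1)\eps$. For $i'=i+1$ it is negative exactly at an ascent. So a wheel is a run of $b$ consecutive letters with no descent. It follows that $\iota_k$ is nonzero on exactly one term, the one with descents at $b,2b,\dots,(k-1)b$. Thus
\[
\Psi_{\iota_k}(P_{b\lambda})=\prod\nolimits_ib\,(-1)^{\lambda_i-1}=b^{\ell(\lambda)}\langle\sfe_k,\sfp_\lambda\rangle.
\]
Both $P_{kb}$ and $\sfp_k$ are primitive, so this identity extends to products of the $\sfe_k$.
\end{proof}

\begin{proposition}\label{rec}
Let $\widetilde{\mathbf m}$ and $\widetilde{\mathbf m}'$ be attached to $M=M(\mu,M')$ and $M'$ as in Proposition \ref{tr}, both for the fraction $a/b$. Then $\widetilde{\mathbf m}\doteq B_\mu(T)\,\widetilde{\mathbf m}'$. Hence the numerators given by Proposition \ref{expand} satisfy $R\doteq\mathbb B_\mu R'$.
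\end{proposition}

\begin{proof}
Write a partition of $n$ as $b\lambda\cup\nu$, where no part of $\nu$ is divisible by $b$. Then $P_\nu$ is a combination of words $u$ in the generators of $\nn'$. The configurations entering $\Psi_{F_M}(P_{b\lambda}u)$ contain at most $|\lambda|$ disjoint wheels. By Proposition \ref{block}(i), the value is zero unless $|\lambda|=q$.

Let $|\lambda|=q$. Fix the letters of $u$, and take $J$ to the left of their classes. As a function of the remaining letters $E_{j,1}(x)$, the value of $F_M$ belongs to $\mathcal A_q$, by \eqref{period} and Proposition \ref{block}(i). Proposition \ref{block}(ii) and Lemma \ref{local} give
\[
\Psi_{F_M}(P_{b\lambda}u)=T^{-aq(b-1)/2}\,b^{\ell(\lambda)}\chi_\mu(\lambda)\,\Psi_{F_{M'}}(u).
\]
Apply Proposition \ref{tr} to $M$ and to $M'$. Since $\mathsf z_{b\lambda\cup\nu}=b^{\ell(\lambda)}\mathsf z_\lambda\mathsf z_\nu$, we get the first claim. The second follows because the numerator equals $\nabla^{-r/b}\widetilde{\mathbf m}(z^N)$.
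\end{proof}

\subsection{Proof of Theorem \ref{main}(i)}
We construct, by induction on $n$, a simple $\CC_n$-module for which Proposition \ref{expand} gives a numerator $\doteq R_n$. The case $n=0$ is trivial.

Let $0<n<e$, and take the component with $\Z/e$-coordinates $0,-1,\dots,1-n$. It has no roots. Its chambers are the translates of the cube $0<\eta_1<1$, $0<\eta_{i+1}-\eta_i+\vt<1$. In the endomorphism algebra of this cube over $\kk$, the $v_i$ and the $r_w$ with $w\ne1$ generate an ideal of codimension one. The quotient extends to a simple module $M$. Tiling $C_{(n)}$ by translates of the cube gives $F_M=\prod_{i=1}^n(1-T^i)\,V_{(n)}$, as required.

Let $n\ge e$. We check that $q<p$. This is clear for $e=p$. For $e=1$, the mediant $(a+c)/(b+p)$ lies strictly between $a/b$ and $\theta$, so $n<b+p$. Hence $n'<p$. Also, $q\ge p$ forces $b=1$ and $n=p$, and then $c=1$, which is the excluded case. So the induction hypothesis gives a module $M'$ for $n'$, and $M=M((q),M')$ has the required numerator by Proposition \ref{rec}.

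It remains to identify $M^\hh$. If $\nu\subset\tau$ are partitions of $n'$ and $n$, then
\[
\ct(\tau)-\ct(\nu)\le\tbinom n2-\tbinom{n'}2,
\]
with equality only for $\tau=(n)$. Indeed, the $k$-th box of a standard tableau has content at most $k-1$. The coefficient of $\sfs_{(n)}$ in $B_{(q)}(T)\sfs_{(n')}$ is $1-T^e$. Since $r>0$, induction shows that the lowest term of $\mathbb B_{(q)}R_{n'}$ is $\sfs_{(n)}$. So $M^\hh$ is nonzero, and its lowest graded piece is the trivial representation. By Proposition \ref{transfer}, it is a shift of $L_n$. \qed

\subsection{Proof of Theorem \ref{main}(ii)}
Here $n=p$ and $N\theta=1$. By part (i), for transcendental $c$ the numerator of $L_p$ is $z^{\binom p2}\nabla^{-1}\mathbf m(z^p)$ with $\mathbf m=(1-T^p)\sfp_p$. Take the flat limit at $c=1$ of the maximal graded submodule of $\kk[x]$. The quotient $E$ has the same numerator, and it maps onto $L_p$.

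The element $\sum u_i$ acts on the degree $d$ part of $L_p$ by $d-\binom p2$. It acts on the lowest piece of $\kk[x]\otimes S^\tau$ by $-\ct(\tau)$. Expanding $L_p$ in standard modules, we see that it also has a numerator $z^{\binom p2}\nabla^{-1}\mathbf m(z^p)$, for some $\mathbf m$ with coefficients in $\Z((T))$. For both modules, the graded weight multiplicities are the values of $\sum m_\tau V_\tau$ at the points $\eta(\zeta)$.

Now $b=1$, and the terms of $V_\tau$ at a block point are semistandard tableaux with labelled entries. So at a block point of type $\lambda$,
\[
\sum m_\tau V_\tau=\lambda!\,\langle g,\sfh_\lambda\rangle,\qquad g=\mathbf m[X/(1-T)].
\]
For $\lambda\ne(1^p)$ there are fewer than $p$ groups, and they can be placed on $\R/\Z$ more than $1/p$ apart. So these chambers occur for $\theta'=\theta$, and they contain permuted points $\eta(\zeta)$.

For $E$ we have $g=\sfp_p$. Hence for its quotient $L_p$ we have $\langle g,\sfh_\lambda\rangle=0$ unless $\lambda=(p)$ or $(1^p)$. This means that $g=A\sfp_p+A'\sfe_p$. The weight $(0,\dots,0)$ has graded multiplicity $p!$ in $E$ and $p!\,A$ in $L_p$. By Kato's theorem \cite[Theorem 4.3.2]{Kl}, its multiplicity in any module over the degenerate affine Hecke algebra is divisible by $p!$. So $A\in\{0,1\}$.

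Finally, $\sfe_p[(1-T)X]=(1-T)\sum_i(-T)^i\sfs_{(i+1,1^{p-1-i})}$. After we put $T=z^p$ and apply $\nabla^{-1}$, this becomes a multiple of $\sfp_p$, which vanishes on $p$-regular classes. So the Brauer character of $L_p$ is $A$ times that of $E$. Therefore $A=1$. \qed

\subsection{Proof of Theorem \ref{other}}
Iterating the construction $M(\mu,M')$ gives a simple module $M$ with the stated numerator. We must find its lowest term. For a real $\theta'\in(a/b,\theta]$, define the \emph{height} of a monomial $T^d\sfs_\tau$ of $\mathbf m$ to be $d-\theta'\ct(\tau)$. Since $p>n$, the number $\theta'$ is not a fraction of order $n$. So the chambers for $\theta'$ are the objects of $\CC_n$. Moreover, the contents of a partition of $n$ can be recovered from their multiples by $\theta'$ modulo $\Z$. Hence the apexes $o_\tau$ lie in different $W$-orbits.

We claim that the minimal height $H$ is attained only once. By Proposition \ref{expand}, $M_{\eta,d}=0$ if $d+|\eta|<H$. If $T^d\sfs_\tau$ has height $H$ and $\eta\in C_\tau$ is close to $o_\tau$, then $M_{\eta,d}\ne0$, since no other monomial contributes there.

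Suppose that $T^{d_1}\sfs_\sigma$ is a second such monomial, with a point $\eta_1$. By simplicity, some $r_w$ maps $M_{\eta,d}$ nontrivially to $M_{\eta_1,d_1}$. We may take all the paths through the coordinatewise minimum $\eta_2$ of $w\eta$ and $\eta_1$, since the value of any wall or root at $\eta_2$ lies between its values at the ends. Now $|wo_\tau|=|o_\sigma|$, and $wo_\tau$ is bounded away from $o_\sigma$. So $d_1+|\eta_2|<H$ and $M_{\eta_2,d_1}=0$. This contradiction proves the claim.

By continuity, the monomial of minimal height does not depend on $\theta'$. By induction, the lowest term in $T$ of $\widetilde{\mathbf m}'$ is $\sfs_\nu$, where $\nu=\sum_{i\ge2}b_i\mu^i$. So the lowest term of $\widetilde{\mathbf m}$ is $\sfs_{\mu^1}[\sfp_b]\,\sfs_\nu$. The leading Schur function of this product in the dominance order is $\sfs_{b\mu^1+\nu}$, with coefficient $1$. It has strictly the largest content, so it has minimal height for $\theta'$ near $a/b$. Hence it also has minimal height for $\theta'=\theta$, and $M^\hh$ is a shift of $L(b\mu^1+\nu)$. \qed

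\subsection{Proof of Corollaries \ref{dim} and \ref{ER}}
Put $y=z^{-kr}$ and $D=y^{1/2}-y^{-1/2}$. The operator $\nabla^{-r/b}\sfp_{kb}\nabla^{r/b}$ adds a signed rim hook of size $kb$, weighted by $y$ raised to its mean content. By the boson--fermion correspondence \cite[\S14.10]{Ka}, it is the operator
\begin{equation}\label{vertex}
g\longmapsto D^{-1}\,[u^{kb}]\Bigl(g[X+D/u]\cdot\sum\nolimits_i\sfh_i[DX]\,u^i\Bigr).
\end{equation}
The graded Frobenius characteristic is obtained from the numerator by $X\mapsto X/(1-z)$. Make this substitution, multiply \eqref{vertex} by $1-z^{Nek}$, and let $z\to1$. The limit is multiplication by $\frac{Ne}r\sfh_{kb}[krX]$. So the ungraded character of $L_n$ is that of $L_{n'}$ times
\[
[u^q]\,\exp\Bigl(\sum\nolimits_k\frac{Ne}{kr}\,\sfh_{kb}[krX]\,u^k\Bigr).
\]
Setting $\sfp_1=1$ and $\sfp_i=0$ for $i>1$ gives Corollary \ref{dim}.

For $t=0$ we have $q=r=1$. Apply \eqref{vertex} to $g=\sfh_{n'}$, with $D=z^{-1/2}(1-z)$. We find that the Frobenius characteristic of $L_n$ is
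\[
[p]_z\prod_{i=1}^{n'}(1-z^i)\cdot\Bigl(z^{n'}\sfh_b\,\sfh_{n'}\bigl[\tfrac X{1-z}\bigr]+(1-z)\sum_{i<n'}z^i\,\sfh_{n-i}\,\sfh_i\bigl[\tfrac X{1-z}\bigr]\Bigr).
\]
So the Hilbert series is $[p]_z\,[n']_z!\,Q$, where
\[
Q=\binom n{n'}z^{n'}+\sum_{i<n'}\binom niz^i(1-z)^{n'+1-i}.
\]
Modulo $z^{n'+1}$, the binomial theorem gives $Q\equiv(1-z)^{n'+1-n}$. The coefficient of $z^{n'+1}$ in $Q$ is $\sum_{i<n'}(-1)^{n'+1-i}\binom ni=\binom{n-1}{n'-1}$. This proves the formula for $h(z)$. For $t=1$ and $c\notin\Fp$, the numerator is obtained from the one for $t=0$ by $z\mapsto z^p$. Corollary \ref{ER} follows. \qed

\end{document}
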